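\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\s}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\Te}{\Theta}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
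\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\subjclass[2020]{35Q55, 35B33, 35A01, 58J90}

\title[NLS beyond the Trudinger-Moser threshold]{Global regularity beyond the Trudinger-Moser threshold for the Schr\"odinger equation \\ on tori and spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing Schr\"odinger equation on a closed surface, with a general nonlinearity of the Trudinger-Moser growth. On every flat torus and every Zoll surface, including the round sphere, we prove global well-posedness in the energy space without any restriction on size or symmetry. For $H^2$ data, the amplitude grows at most like $\sqrt{\log t}$ and the $H^2$ norm at most polynomially, at every energy. The same holds for the Dirichlet problem on rectangles. The geometry enters through a single Strichartz estimate.
\end{abstract}

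\maketitle
\tableofcontents

\section{Introduction}
On a closed surface $M$, the Trudinger-Moser inequality \cite{Mo,Fo} states that
\EQ{ \label{TM}
 u\in H^1(M),\ \int_M u\,dx=0,\ \|\na u\|_{L^2}^2\le 4\pi \implies \int_M e^{|u|^2}dx\le C.}
It fails above $4\pi$ because of functions that concentrate with a logarithmic profile. Ibrahim, Masmoudi, Nakanishi and Sani \cite{IMNS} analyzed this concentration on the plane and on the disk. They located the threshold among the nonlinear energies $\int g(u^2)dx$ for attaining the maximum at the level $4\pi$, and drew consequences for standing waves of the Schr\"odinger equation.

The same concentration is the obstacle in the time-dependent problem. We consider the defocusing equation
\EQ{ \label{NLS}
 i\p_t u+\De u=g'(|u|^2)u,\qquad u(0)=u_0,\qquad u:\R\times M\to\C,}
which formally conserves the mass $\|u\|_{L^2}^2$ and the energy
\EQ{
 E(u):=\int_M\bigl[|\na u|^2+g(|u|^2)\bigr]dx.}
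The model case $g(s)=e^s-1-s$ is the energy-critical Schr\"odinger equation in two dimensions. For $E(u)<4\pi$, the inequality \eqref{TM} controls the nonlinearity with room to spare. The question of this paper is whether solutions of larger energy stay regular on a compact surface, where waves cannot escape.

On $\R^2$, small data were treated by Nakamura and Ozawa \cite{NO}. Colliander, Ibrahim, Majdoub and Masmoudi \cite{CIMM} proved global well-posedness for $E\le4\pi$. They called the range $E>4\pi$ supercritical, and showed that the flow fails to be uniformly continuous on some bounded sets of $H^1$. Scattering, with the cubic term removed, was obtained for $E<4\pi$ in \cite{IMMN}, and for radial data with $E=4\pi$ in \cite{BIP}. For the wave equation, Struwe \cite{St} removed the restriction on the energy, using the flux through light cones, which has no counterpart for \eqref{NLS}.

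On compact surfaces, Longmou-Moffo and Sy \cite{LS} recently constructed global solutions with exponential nonlinearity by means of invariant measures. We know of no result there covering all data. In contrast, the energy-critical problem with a power nonlinearity has been solved for large data on $\mathbb{T}^3$ by Ionescu and Pausader \cite{IP}, on $S^3$ by Pausader, Tzvetkov and Wang \cite{PTW}, and on tori of all dimensions $d\ge3$ by Kwak \cite{Kw}. That line of work rests on Euclidean space-time bounds and a stability theory which are uniform on bounded sets of $H^1$. The instability found in \cite{CIMM} is an obstacle to such an approach here.

We make the following assumptions on the nonlinearity and on the surface.

\medskip
\underline{Assumption (G)}
\begin{itemize}
\item $g:[0,\I)\to\R$ is $C^3$, and $|g'''(s)|\le Ce^{Cs}$ for some constant $C$.
\item There is $\ka_1>0$ such that $sg'(s)\ge(1+\ka_1)g(s)>0$ for all large $s$.
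\end{itemize}

\medskip
\underline{Assumption (S)}
\begin{itemize}
\item $M$ is a smooth compact connected Riemannian surface without boundary.
\item There is $p\in[4,\I)$ such that for every $\de>0$,
\EQ{ \label{S}
 \|e^{it\De}\fy\|_{L^p([0,1];L^\I(M))}\le C_\de\|\fy\|_{H^{1-2/p+\de}(M)}.}
\end{itemize}

\medskip
Assumption (G) is a variant of Assumption (A) in \cite{IMNS}. It holds for $g(s)=e^{\al s}-1-\al s$ with any $\al>0$, and for the threshold nonlinearity $se^s/(4+2\zeta(3)+s^2)$ found in that paper. No sign is prescribed at bounded amplitude. The exponent $1-2/p$ in \eqref{S} is the one given by the Euclidean scaling. Our main result is the following.

\begin{thm} \label{thm:main}
Assume {\rm(G)} and {\rm(S)}.
\begin{enumerate}
\item For every $u_0\in H^1(M)$, the equation \eqref{NLS} has a unique solution $u\in C(\R;H^1(M))$. It conserves the mass and the energy, and the map $u_0\mapsto u$ is continuous from $H^1$ to $C([-T,T];H^1)$ for every $T>0$.
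\item If $u_0\in H^2(M)$, then $u\in C(\R;H^2(M))$, and for all $t\in\R$,
\EQ{ \label{growth}
 &\|u(t)\|_{L^\I}^2\le A\log\bigl(2+|t|+\|u_0\|_{H^2}\bigr),\\
 &\|u(t)\|_{H^2}\le\bigl(2+|t|+\|u_0\|_{H^2}\bigr)^A,}
where $A$ depends only on $M$, $g$, and an upper bound for the mass and the energy. If $g$ and $u_0$ are smooth, then so is $u$.
\end{enumerate}
\end{thm}

Recall that a Zoll surface is one whose geodesics are all closed with the same length.

\begin{thm} \label{thm:ex}
Every flat torus and every Zoll surface satisfies {\rm(S)}. Hence Theorem \ref{thm:main} holds on all of them, in particular on $\mathbb{T}^2$ and on the round sphere.
\end{thm}

\begin{cor} \label{cor:rect}
Assume {\rm(G)}, and let $\Om$ be a rectangle in $\R^2$ or a round hemisphere. Then the Dirichlet problem for \eqref{NLS} on $\Om$ is globally well-posed in $H^1_0(\Om)$, and \eqref{growth} holds for $u_0\in H^2\cap H^1_0(\Om)$.
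\end{cor}

Thus the level $4\pi$, which is sharp for the inequality, is not a threshold for the regularity of the defocusing flow. The first bound in \eqref{growth} says that the Br\'ezis-Gallou\"et inequality \cite{BG} persists for all time with the initial $H^2$ norm, up to the term $|t|$. The second bound extends the polynomial growth known for power nonlinearities (see \cite{PTV} and the references therein) to the critical growth, at all energies.

We do not treat nonlinearities growing faster than $e^{Cs}$, nor the disk. On a general closed surface, the estimate of Burq, G\'erard and Tzvetkov \cite{BGT} gives \eqref{S} with $1-1/p$ in place of $1-2/p$, which is not enough for our argument. Assumption (S) is used only in Lemma \ref{lem:count}.

Let us describe the proof. In \cite{IMNS}, concentration is parametrized by the height of the function at a given radius. Similarly, we use
\EQ{ \label{height}
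 h_j(\fy):=j^{-1/2}\|S_j\fy\|_{L^\I},}
where $S_j$ is the projection to frequencies $\lesssim2^j$. The energy bounds $h_j$, but the equation is subcritical only when $h_j$ is small. So suppose that $h_n$ is small at one scale $n$. Much higher peaks may still exist at finer scales, and they act on the frequency $2^n$ like point sources. We bound their effect in three steps.

First, a peak must be built up over many dyadic scales, most of which carry little energy. We use the densities of those dyadic pieces as weights in a Morawetz estimate, so that the multiplier follows the peaks wherever they go. After summing over the scales, the pressure of the peaks appears with a coefficient of order one, while the errors are $O(n^{-1/4})$.

Second, this logarithmic gain shows that over short times the lower part of a peak can only come from linear focusing. Since linear focusing is brief, the gain improves to a power $4^{-cn}$.

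Third, peaks can recur, because waves return. Indeed the linear flow is periodic on the square torus and on the round sphere. We count the peaks of all scales together. A peak at the scale $n$ disturbs only the frequencies above $2^{(1+c)n}$, and this gap closes a recursive inequality for their number.

It follows that almost no energy crosses a scale at which the height is small. An induction on the energy then produces such a scale, uniformly in time.

Several ingredients are borrowed. The first step is a frequency-localized interaction Morawetz estimate in the tradition of \cite{CKSTT2,CGT,PV,Do}, and averaging a virial weight over scales appears in \cite{DM}. Restarting the Duhamel formula by means of the energy bound is the idea of the long-time Strichartz estimates \cite{Do}. The local mass conservation and the induction on energy go back to Bourgain \cite{Bo99}. The almost conserved energy is that of the $I$-method \cite{CKSTT1}, which we estimate by the commutator argument of \cite{CET}. The modified energy for the $H^2$ norm is as in \cite{PTV}.

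Section \ref{sect:not} fixes the notation. Section \ref{sect:red} reduces Theorem \ref{thm:main} to the almost conservation law. Sections \ref{sect:first}, \ref{sect:next} and \ref{sect:count} carry out the three steps, and Section \ref{sect:ex} treats the examples. Two explicit computations are placed in the appendices.

\section{Notation} \label{sect:not}
We write $\|\cdot\|_r$ for the $L^r(M)$ norm and $d(x,y)$ for the distance. The force and the pressure are
\EQ{
 F(z):=g'(|z|^2)z,\qquad P(z):=|z|^2g'(|z|^2)-g(|z|^2).}
Adding a constant to $g$ does not change \eqref{NLS}, and multiplying $u$ by $\sqrt\al$ replaces $g(s)$ with $\al g(s/\al)$. Hence we may assume that $g\ge0$ and that, for some $\ka\in(0,1]$,
\EQ{ \label{F}
 &|P(z)|+|z||F(z)|+\sum_{i=0}^2|D^iF(z)|\le Ce^{|z|^2}\quad(z\in\C),\\
 &\ka|z||F(z)|\le P(z)\le|z||F(z)|\quad(|z|\gg1).}
Note that $g(s)$ is increasing for large $s$.

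Fix $B\ge1$. Constants $C$ depend only on $M$ and $g$, while $C_B$ may also depend on $B$. An integer is called \emph{large} if it is at least $k_0$, where $k_0=k_0(M,g,B)$ is increased finitely many times in the proof. A \emph{regular solution} is a solution $u\in C(I;H^2)$ of \eqref{NLS} on a compact interval $I$, with $\|u\|_2^2+E(u)\le B^2$. It conserves the mass and the energy, so $\|u(t)\|_{H^1}\le B$. For such $u$ we write $h_j(t):=h_j(u(t))$.

\subsection{Frequency decomposition}
Let $\chi\in C_c^\I(\R)$ be nonincreasing on $[0,\I)$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\I)$. Put
\[
 S_j:=\chi(-4^{-j}\De),\qquad Q_j:=S_j-S_{j-1}\ \ (j\ge1),\qquad Q_0:=S_0.
\]
Then $S_{j+1}S_j=S_j$ and $S_j1=1$. For every $\psi\in C_c^\I(\R)$, the semiclassical calculus (see \cite[Section 2]{BGT}) gives the standard bounds for the kernel $K_j$ of $\psi(-4^{-j}\De)$:
\EQ{ \label{kernel}
 |K_j(x,y)|+2^{-j}|\na_xK_j(x,y)|\le C_\psi4^j(1+2^jd(x,y))^{-5}.}
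They imply the Bernstein inequalities, which we use freely. In particular,
\EQ{ \label{LP}
 &\|Q_j\fy\|_\I\le C2^j\|Q_j\fy\|_2,\qquad \|\na S_j\fy\|_\I\le C2^j\|\fy\|_{H^1},\\
 &\|\fy-S_j\fy\|_2\le2^{-j}\|\na\fy\|_2,\\
 &\sum_{j\ge0}4^j\bigl(\|Q_j\fy\|_2^2+\|\fy-S_j\fy\|_2^2\bigr)\le C\|\fy\|_{H^1}^2.}
By the Schwarz inequality, there is $C_0$ such that for $1\le i<j$,
\EQ{ \label{Schw}
 &\|S_i\fy\|_\I\le C_0\sqrt i\,\|\fy\|_{H^1},\\
 &\|(S_j-S_i)\fy\|_\I\le C_0\sqrt{j-i}\,\|\na(S_j-S_i)\fy\|_2.}
We fix the constants
\EQ{ \label{const}
 &\nu:=\frac1{10},\qquad \e:=\frac{\ka\nu}{10},\\
 &c:=\min\Bigl\{\frac1{16},\Bigl(\frac{\e}{4C_0B}\Bigr)^2\Bigr\},\qquad \te:=\min\Bigl\{\frac\e2,\frac{\sqrt c}{10}\Bigr\},}
and a smooth $\be:[0,\I)\to[0,1]$ equal to $1$ on $[0,4]$ and to $0$ on $[5,\I)$. Note that $e^{|z|^2}\le2^{j/8}$ for $|z|\le2\nu\sqrt j$. The truncated force
\EQ{ \label{Fi}
 F_i(z):=\be\bigl(|z|/(\te\sqrt i)\bigr)F(z)\quad\text{satisfies}\quad\|F_i\|_{C^2(\C)}\le C2^{ci/2}}
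for large $i$, since $e^{25\te^2}\le2^{c/2}$.

\subsection{Level sets}
Let $\|\fy\|_{H^1}\le B$. By \eqref{LP},
\EQ{ \label{Cheb}
 |\{x\in M\mid|\fy-S_j\fy|>1\}|\le B^24^{-j}.}
Let $0<\mu\le\nu$, $\mu\sqrt k\ge2$ and $k\le m\le\I$. Suppose that $|S_j\fy|\le\mu\sqrt j/2$ on a set $\Om$ for $k\le j<m$. Applying \eqref{Cheb} to each layer $\mu\sqrt j<|\fy|\le\mu\sqrt{j+1}$, we get
\EQ{ \label{layer}
 \int_{\Om\cap\{\mu\sqrt k<|\fy|\le\mu\sqrt m\}}e^{|\fy|^2}dx\le\sum_{j\ge k}B^24^{-j}2^{j/8}\le CB^22^{-k}.}

\begin{lem} \label{lem:split}
Let $\|\fy\|_{H^1}\le B$, let $k$ be large and $k\le m\le\I$. Assume that $h_j(\fy)\le\te$ for all integers $j\in[k,m]$. Put
\[
 \Te:=\int_{|\fy-S_m\fy|>1}|F(\fy)|dx\quad(m<\I),\qquad\Te:=0\quad(m=\I).
\]
Then for $i\ge k$ and $0\le j\le i$,
\EQ{ \label{split}
 &\|F(\fy)-F_i(\fy)\|_1\le C_B4^{-i}+\Te,\\
 &\|Q_jF(\fy)\|_{H^1}\le C_B2^{ci/2}+C4^i\Te.}
\end{lem}
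\begin{proof}
The difference $F(\fy)-F_i(\fy)$ vanishes unless $|\fy|>2\te\sqrt{4i}$. Outside the set defining $\Te$ we have $|\fy|\le2\te\sqrt m$. So the first bound follows from \eqref{layer} with $\mu=2\te$ and with $4i$ in place of $k$. The second follows from the first, \eqref{Fi}, and $\|Q_j\|_{L^1\to H^1}\le C4^j$.
\end{proof}

\subsection{Linear estimates}
By \cite[Lemma 2.5]{BGT} and Bernstein, on every closed surface there is $\al_0\in(0,1]$ such that
\EQ{ \label{disp}
 \|e^{it\De}S_n\|_{L^1\to L^\I}\le C\min(4^n,|t|^{-1})\qquad(|t|\le\al_02^{-n}).}
This gives the $L^4_{t,x}$ Strichartz estimate on intervals of length $\al_02^{-n}$. Summing over such intervals and using Bernstein, we have for any interval $J$
\EQ{ \label{Str}
 \int_J\|e^{it\De}Q_j\fy\|_\I^4dt\le C4^{-j}(1+2^j|J|)\|Q_j\fy\|_{H^1}^4.}
By the Duhamel formula, a solution with $\|u\|_{H^1}\le B$ on an interval $I$ with $|I|\le1$ satisfies
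\EQ{ \label{Str2}
 \|Q_ju\|_{L^4(I;L^\I)}\le C2^{-j/4}\bigl(B+\|Q_jF(u)\|_{L^1(I;H^1)}\bigr).}
Finally, $w=e^{it\De}S_n\fy$ satisfies $\|\p_tw\|_\I\le C4^n\|w\|_\I$. Hence
\EQ{ \label{locconst}
 |t-t'|\le4^{-n}\implies\|w(t')\|_\I\le C\|w(t)\|_\I.}

\section{Reduction to the almost conservation law} \label{sect:red}
For large $k$, we define the energy above the scale $k$ by
\EQ{ \label{def ek}
 e_k(\fy):=\|\na\fy\|_2^2-\|\na S_k\fy\|_2^2+\int_M\bigl[g(|\fy|^2)-g(\min(|\fy|^2,\te^2k))\bigr]dx.}
It lies between $0$ and $E(\fy)$, and decreases to $0$ as $k\to\I$. Since $a^2-b^2\ge(a-b)^2$ for $a\ge b\ge0$, we have for $j>k$
\EQ{ \label{ek ctrl}
 \|\na(S_j-S_k)\fy\|_2^2\le e_k(\fy)-e_j(\fy),\qquad\|\na(1-S_k)\fy\|_2^2\le e_k(\fy).}
Sections \ref{sect:first}--\ref{sect:count} are devoted to the following lemma.

\begin{lem} \label{lem:AC}
Let $u$ be a regular solution on $[t_1,t_2]$ and let $k$ be large. If $h_k(t)\le\te$ for all $t\in[t_1,t_2]$, then
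\EQ{ \label{AC}
 |e_k(u(t_2))-e_k(u(t_1))|\le C_B(1+t_2-t_1)2^{-ck}.}
\end{lem}

In the rest of this section we assume it and prove Theorem \ref{thm:main}. Put $\eta:=\te^2/(8C_0^2)$ and fix an integer $D\ge\max\{2,(2C_0B/\te)^2\}$. By \eqref{Schw} and \eqref{ek ctrl}, for $\|\fy\|_{H^1}\le B$,
\EQ{ \label{gap}
 j\ge Dk,\ \ e_k(\fy)-e_j(\fy)\le2\eta\implies h_j(\fy)\le\te.}

\begin{lem} \label{lem:apriori}
Let $u$ be a regular solution on $[0,T]$, and let $N$ be large with $e_N(u(0))\le\eta$. Then there is a large integer $\s\le C_B(N+\log(2+T))$ such that for all $j\ge\s$ and $t\in[0,T]$,
\EQ{ \label{apriori}
 h_j(t)\le\te,\qquad e_j(u(t))\le e_j(u(0))+C_B(1+T)2^{-cj}.}
\end{lem}
\begin{proof}
Write $e_k(t):=e_k(u(t))$ and $\bar e_k:=\max_{[0,T]}e_k$. Take the least $k_1\ge N$ for which the right side of \eqref{AC}, with $t_2-t_1=T$, is at most $\eta/2$. We claim that
\EQ{ \label{step}
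 \bar e_{Dk}\le\max(\bar e_k-\eta,\,2\eta)\qquad(k\ge k_1).}
Suppose that $e_{Dk}(t_2)$ exceeds the right side for some $t_2$. Let $t_1\in[0,t_2]$ be the least time such that $e_{Dk}\ge e_{Dk}(t_2)-\eta$ on $[t_1,t_2]$. On this interval $e_k-e_{Dk}\le2\eta$, so $h_{Dk}\le\te$ by \eqref{gap}. Then Lemma \ref{lem:AC} gives $e_{Dk}(t_1)\ge e_{Dk}(t_2)-\eta/2$. By continuity this forces $t_1=0$. Hence $e_{Dk}(0)>3\eta/2$, which contradicts $e_N(0)\le\eta$.

Since $\bar e_{k_1}\le B^2$, iterating \eqref{step} $m=\lceil B^2/\eta\rceil$ times yields $\bar e_{D^mk_1}\le2\eta$. By \eqref{gap}, the first bound in \eqref{apriori} holds with $\s=D^{m+1}k_1$. The second then follows from Lemma \ref{lem:AC}.
\end{proof}

The next lemma provides the stability needed in the energy space.

\begin{lem} \label{lem:stab}
Let $u\in C([0,T];H^1)$ be a solution with $\|u(t)\|_{H^1}\le B$. Suppose that $h_j(u(t))\le\te$ for all $t$ and all $j\ge\s$, where $\s$ is large. Then
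\[
 \int_0^T\exp(\|u(t)\|_\I^2)dt\le C_B(1+T)2^\s.
\]
\end{lem}
\begin{proof}
We may assume $T\le1$. By Lemma \ref{lem:split} with $m=\I$ and \eqref{Str2}, we have $\|Q_ju\|_{L^4L^\I}\le C_B2^{-3j/16}$ for $j\ge\s$. Hence
\[
 Y(t):=\sum_{j>\s}2^{j/8}\|Q_ju(t)\|_\I
\]
is bounded by $C_B$ in $L^4(0,T)$. Let $j\ge\s$ be the least integer with $2^{j/8}\ge Y(t)$. Then $\|u(t)\|_\I\le\te\sqrt j+1$, so that $\exp(\|u(t)\|_\I^2)\le C2^{j/8}\le C(2^\s+Y(t))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By time reversal it suffices to consider $t\ge0$.

We begin with (2). Since $\|F(\fy)\|_{H^2}\le C(\|\fy\|_\I)(1+\|\fy\|_{H^2})$, the usual contraction argument gives a local solution in $H^2$, which continues as long as it is bounded in $L^\I$. Suppose that it exists on $[0,T]$, and put $R:=2+T+\|u_0\|_{H^2}$. By \eqref{LP} and \eqref{Schw}, $\|u_0\|_\I^2\le C_B\log R$. So for $j\ge C_B\log R$ the integral in \eqref{def ek} vanishes at $\fy=u_0$, and $e_j(u_0)\le CR^24^{-j}$. Lemma \ref{lem:apriori} then gives $\s\le C_B\log R$ such that
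\[
 e_j(u(t))\le2^{-cj/2}\qquad(j\ge\s,\ 0\le t\le T).
\]
By \eqref{ek ctrl} and \eqref{LP}, we deduce that on $[0,T]$
\EQ{ \label{frac}
 \|u(t)\|_\I^2\le C_B\log R,\qquad\|u(t)\|_{H^{1+c/8}}\le R^{C_B}.}
Thus the solution is global and the first bound in \eqref{growth} holds. The second is derived from \eqref{frac} in Appendix \ref{app:H2}. For smooth $g$, the $L^\I$ bound propagates every $H^m$ norm by the Moser estimates and Gronwall's lemma.

We turn to (1). Let $\cK\subset H^1$ be compact. By Trudinger's inequality, $e^{|\fy|^2}$ is bounded in every $L^r$ with $r<\I$, uniformly for $\fy\in\cK$. Hence $F:H^1\to L^2$, $E$ and $e_k$ are continuous on $H^1$, and Dini's theorem gives $\sup_\cK e_k\to0$. Also $\sup_\cK h_j\to0$, because the $h_j$ are uniformly bounded seminorms on $H^1$ that tend to $0$ on bounded functions.

Any solution in $C([0,T];H^1)$ has compact range, so Lemma \ref{lem:stab} applies to it. For two such solutions, \eqref{F} and Gronwall's lemma give
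\EQ{ \label{L2}
 \|(u-v)(t)\|_2\le\|(u-v)(0)\|_2\exp\Bigl(C\int_0^T\bigl(e^{\|u\|_\I^2}+e^{\|v\|_\I^2}\bigr)dt'\Bigr).}
This proves uniqueness.

Let $u_{0,n}\in H^2$ converge to $u_0$ in $H^1$. The corresponding solutions satisfy \eqref{apriori} with $B$ and $\s$ independent of $n$. By Lemma \ref{lem:stab} and \eqref{L2}, they form a Cauchy sequence in $C([0,T];L^2)$. By \eqref{apriori} and \eqref{ek ctrl}, their high frequencies are small in $H^1$, uniformly in $n$ and $t$. So they converge in $C([0,T];H^1)$ to a solution, which conserves the mass and the energy. The bounds \eqref{apriori} pass to the limit. Repeating the argument with $u_{0,n}\in H^1$ therefore gives the continuous dependence.
\end{proof}

\section{First estimate of the concentrating force} \label{sect:first}
In this and the next two sections, $u$ is a regular solution on $I$, and we abbreviate $F=F(u)$ and $P=P(u)$. Put
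\EQ{
 \Pi_n(t):=\int_{|u(t)|>\nu\sqrt n}|u||F|dx,\qquad\tau_n:=n^{1/4}4^{-n}.}
Note that $\Pi_n$ is nonincreasing in $n$.

\begin{lem} \label{lem:first}
Let $n$ be large, $t_0\in I$ and $h_n(t_0)\le\e$. Then, with $I_n:=I\cap[t_0-\tau_n,t_0+\tau_n]$,
\EQ{ \label{first}
 \int_{I_n}\Pi_n\,dt\le C_B4^{-n}=C_Bn^{-1/4}\tau_n.}
\end{lem}

The proof occupies the rest of this section.

\subsection{Persistence of the height}
For $x\in M$, take a real Lipschitz function $\zeta$ supported in the ball of radius $2^{-n}$ around $x$, with $\|\zeta\|_2=1$, $\|\zeta\|_\I\le C2^n$ and $\|\na\zeta\|_\I\le C4^n$. By \eqref{LP}, the norm $\|\zeta u(t)\|_2$ differs from $|S_nu(t,x)|$ by at most $CB$. The local conservation of mass gives
\[
 \bigl|\p_t\|\zeta u\|_2^2\bigr|=4\Bigl|\int\zeta\na\zeta\cdot\im(\bar u\na u)dx\Bigr|\le C4^nB\|\zeta u\|_2.
\]
Hence $|S_nu(t,x)|\le\e\sqrt n+CB(1+4^n|t-t_0|)$. Since $n$ is large,
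\EQ{ \label{persist}
 h_n(t)\le2\e\qquad(t\in I_n).}

\subsection{The multiplier}
Let $\varrho$ be a smooth function on $M\times M$ which equals $d(x,y)^2$ near the diagonal and is positive off the diagonal. Put
\[
 Z_j:=(1+4^j\varrho)^{1/2},\qquad a_j:=4^{-j}Z_j.
\]
Then $Z_j$ is comparable to $1+2^jd(x,y)$. With all derivatives taken in $x$, we have (see Appendix \ref{app:weight})
\EQ{ \label{aj}
 &|\na a_j|\le C2^{-j},\qquad\na^2a_j\ge-C2^{-j},\qquad|\De^2a_j|\le C4^j,\\
 &\De a_j=Z_j^{-1}+Z_j^{-3}+O(2^{-j}).}
Let $\la:=n^{-1/4}$. For $j\ge n$ define
\EQ{
 &d_j(t):=2^j\|Q_ju\|_2,\qquad b_j(t):=2^j\|u-S_ju\|_2,\\
 &W_j(t,y):=\be\Bigl(\frac{|S_ju(t,y)|}{\e\sqrt j}\Bigr)\,\be\Bigl(\frac{d_j(t)}{\la}\Bigr)\,4^j|Q_ju(t,y)|^2,\\
 &m_j(t):=\int W_j\,dy.}
Thus $W_j$ is the energy density of the $j$-th piece, kept only where the height is small and only when that piece has little energy. We have
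\EQ{ \label{mj}
 m_j\le\min(d_j^2,\,5\la d_j),\qquad\sum_j(d_j^2+b_j^2)\le CB^2.}
Define
\EQ{
 &X_j(t,x):=\int\na_xa_j(x,y)W_j(t,y)dy,\\
 &\om_j(t,x):=\int(Z_j^{-1}+Z_j^{-3})(x,y)W_j(t,y)dy.}
By \eqref{aj},
\EQ{ \label{Xj}
 &|X_j|\le C2^{-j}m_j,\qquad\na X_j\ge-C2^{-j}m_j,\qquad|\De\dv X_j|\le C4^jm_j,\\
 &|\dv X_j-\om_j|\le C2^{-j}m_j,\qquad0\le\om_j\le2m_j,\qquad\|\om_j\|_1\le C2^{-j}m_j.}
With $v:=u-S_ju$, the Morawetz action is
\EQ{ \label{Mj}
 \cM_j(t):=\int X_j\cdot\im(\bar v\na v)dx,\qquad|\cM_j|\le C_B4^{-j}.}
We have $i\p_tv+\De v=F-S_jF$ and $2\re(\bar F\na u)=\na g(|u|^2)$. Integration by parts therefore gives
\EQ{ \label{virial}
 \cM_j'={}&2\int\na X_j(\na v,\na\bar v)-\frac12\int|v|^2\De\dv X_j+\int\p_tX_j\cdot\im(\bar v\na v)\\
 &-\re\int\overline{S_jF}\,(2X_j\cdot\na v+v\dv X_j)-2\re\int\bar FX_j\cdot\na S_ju\\
 &+\int\bigl[P-\re(\bar FS_ju)\bigr]\dv X_j.}

\subsection{The error terms}
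Put $q(t):=n^{-1/2}(1+\Pi_n(t))$. Split $F=F^\flat+F^\sharp$ according to whether $|u|\le\nu\sqrt j$ or $|u|>\nu\sqrt j$. Then $\|F^\flat\|_\I\le C2^{j/8}$ and $\|F^\sharp\|_1\le Cq$. By Bernstein,
\EQ{ \label{SjF}
 \|S_jF\|_2+\|Q_jF\|_2\le C2^jq,\qquad\|S_jF\|_\I\le C4^jq.}

By \eqref{Xj}, the first term in \eqref{virial} is at least $-C_Bm_jq$. The second is at most $Cm_jb_j^2\le C_B\la d_jb_j$ in modulus.

For the third term, the equation and \eqref{SjF} give
\[
 2^j\|\p_tQ_ju\|_2\le C4^j(d_j+q),\qquad\|\p_tS_ju\|_\I\le C_B4^j(1+q).
\]
We differentiate the three factors of $W_j$. Since $\p_tW_j=0$ unless $d_j\le5\la$, we get
\[
 \|\p_tW_j\|_1\le C_B4^j\Bigl[d_j^2(1+q)+\frac{d_j^2}{\la}(d_j+q)+d_j(d_j+q)\Bigr]1_{d_j\le5\la}\le C_B4^jd_j(\la+q).
\]
As $|\p_tX_j|\le C2^{-j}\|\p_tW_j\|_1$ and $\|v\|_2=2^{-j}b_j$, the third term is at most $C_Bd_jb_j(\la+q)$ in modulus.

The fourth term is at most $C_B2^{-j}m_j\|S_jF\|_2\le C_Bm_jq$ in modulus. The fifth is bounded by
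\[
 C2^{-j}m_j\bigl(\|F^\flat\|_2\|\na S_ju\|_2+\|F^\sharp\|_1\|\na S_ju\|_\I\bigr)\le C_Bm_jq.
\]

In the last term we may replace $\dv X_j$ with $\om_j$, at the cost of
\[
 C_B2^{-j}m_j\sqrt j\,(2^{j/8}+\Pi_n)\le C_Bm_jq.
\]
On $\{|u|\le\nu\sqrt j\}$ we have $|P|+|F||S_ju|\le C_B2^{j/4}$. By the bound on $\|\om_j\|_1$, the integral of $\om_j(|P|+|F||S_ju|)$ over this set is also at most $C_Bm_jq$.

It remains to consider $\{|u|>\nu\sqrt j\}$. If $W_j(y)\ne0$, then \eqref{LP} gives
\[
 |S_ju(x)|\le5\e\sqrt j+CB2^jd(x,y).
\]
Since $2^jd\le CZ_j$, it follows that $\om_j|S_ju|\le5\e\sqrt j\,\om_j+CBm_j$. Moreover $5\e\sqrt j\,|F|\le\frac\ka2|u||F|\le\frac12P$ on this set, by \eqref{const} and \eqref{F}. Its contribution is therefore at least $\frac12\int_{|u|>\nu\sqrt j}\om_jP-C_Bm_jq$.

Altogether,
\EQ{ \label{Mj'}
 \cM_j'\ge\frac12\int_{|u|>\nu\sqrt n}\om_jP\,dx-C_B(d_j^2+d_jb_j)(\la+q).}

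\subsection{The main term}
Fix $t\in I_n$ and let
\[
 \Om:=\{x\in M\mid|S_ju(x)|\le3\e\sqrt j\ \text{ for all }j\ge n\}.
\]
We claim that
\EQ{ \label{om low}
 \sum_{j\ge n}\om_j(x)\ge C^{-1}\e^2\qquad(x\notin\Om).}
Let $k\ge n$ be the first index with $|S_ku(x)|>3\e\sqrt k$. By \eqref{persist}, we have $k>n$ and $\sum_{n<j\le k}|Q_ju(x)|\ge\e\sqrt k$. The indices with $d_j>\la$ contribute at most
\[
 C\sum_jd_j^2/\la\le CB^2n^{1/4}\le\e\sqrt k/2.
\]
Let $G$ be the set of the remaining $j\in(n,k]$. By the Schwarz inequality,
\EQ{ \label{G}
 \sum_{j\in G}|Q_ju(x)|^2\ge\e^2/4.}
For $j\in G$ and $d(x,y)\le2^{-j}j^{1/4}$, \eqref{LP} gives
\[
 |S_ju(y)|\le3\e\sqrt j+CB(1+j^{1/4})\le4\e\sqrt j.
\]
So both cut-offs in $W_j(y)$ are equal to $1$ there. Writing $Q_ju=S_{j+1}Q_ju$ and using \eqref{kernel}, we obtain
\[
 |Q_ju(x)|^2\le C\int\frac{4^j|Q_ju(y)|^2}{(1+2^jd(x,y))^5}dy\le C\om_j(x)+Cd_j^2/j.
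\]
Summing over $G$ and using \eqref{G} and \eqref{mj} proves \eqref{om low} for large $n$.

By \eqref{layer} with $\mu=\nu$, the set $\Om$ contributes at most $C_B2^{-n}$ to $\Pi_n$. We now integrate \eqref{Mj'} over $I_n$ and sum over $j\ge n$. Using \eqref{mj}, \eqref{Mj}, \eqref{om low} and \eqref{F}, we find
\[
 \int_{I_n}\Pi_n\,dt\le C_B4^{-n}+C_B\int_{I_n}\bigl(n^{-1/4}+n^{-1/2}\Pi_n\bigr)dt.
\]
For large $n$ the last term is absorbed into the left side, which is finite. This proves Lemma \ref{lem:first}. \qed

\section{The next estimate} \label{sect:next}
We now turn the logarithmic gain into a power.

\subsection{Selection of time intervals}
Let $\cD_n:=\{[i4^{-n},(i+1)4^{-n})\mid i\in\Z\}$. We call its elements cells of order $n$. Suppose that $h_k\le\mu$ on an interval $J\subset I$. For $n>k$, a cell $L\in\cD_n$ is \emph{high} if $h_n(t)>\mu$ for some $t\in L\cap J$. Let $\cF_n(J,k,\mu)$ be the set of high cells of order $n$ that are not contained in a high cell of lower order. These selected cells, of all orders, are pairwise disjoint. For $t\in J$,
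\EQ{ \label{select}
 &t\in L\in\cF_n\implies h_j(t)\le\mu\quad(k\le j<n),\\
 &t\text{ is in no selected cell}\implies h_j(t)\le\mu\quad(j\ge k).}
There are only finitely many selected cells, because $u$ is bounded.

\subsection{The power gain}
\begin{lem} \label{lem:next}
Let $s$ be large, and let $J\subset I$ be an interval with $|J|\le4^{-s}$ on which $h_s\le\e/2$. Then
\EQ{ \label{next}
 \int_J\int_{|u-S_su|>1}|F|\,dx\,dt\le4^{-(1+c)s}.}
\end{lem}
\begin{proof}
Let $\cF_n:=\cF_n(J,s,\e)$. By \eqref{Schw} and the choice of $c$, this set is empty unless $n\ge(1+4c)s$.

Let $t\in L\cap J$ with $L\in\cF_n$. We use \eqref{Cheb} where $|u|\le\nu\sqrt s$, and \eqref{layer} where $\nu\sqrt s<|u|\le\nu\sqrt{n-1}$. This bounds the inner integral in \eqref{next} by $C_B2^{-s}+\Pi_{n-1}(t)$. Outside the selected cells the bound is just $C_B2^{-s}$. By \eqref{select} and Lemma \ref{lem:first}, $\int_{L\cap J}\Pi_{n-1}dt\le C_B4^{-n}$. So the left side of \eqref{next} is at most
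\EQ{ \label{sum}
 C_B8^{-s}+C_B\sum_{n\ge(1+4c)s}4^{-n}\,\#\cF_n.}

To count $\cF_n$, put $n':=\lfloor(1-c)n\rfloor$, so that $s\le n'<n$. In each $L\in\cF_n$ choose $t\in L\cap J$ with $h_n(t)>\e$. Since $h_{n'}(t)\le\e$,
\EQ{ \label{jump}
 \|(S_n-S_{n'})u(t)\|_\I\ge\e(\sqrt n-\sqrt{n'})\ge\e c\sqrt n/2.}
Divide $J$ into at most $C(1+2^n4^{-s})$ intervals $J'$ of length at most $\al_02^{-n}$. Let $t_1$ be the left end of the interval $J'$ containing $t$. We claim that
\EQ{ \label{Duh}
 \Bigl\|(S_n-S_{n'})\int_{t_1}^te^{i(t-t')\De}F(t')dt'\Bigr\|_\I\le C_Bn^{1/4}.}

The part $\be(4|u|/(\nu\sqrt n))F$ of the force has $H^1$ norm at most $C_B2^{n/8}$. By \eqref{Schw}, it contributes at most $C_B\sqrt n\,2^{n/8}2^{-n}$. The rest has $L^1$ norm at most $Cn^{-1/2}\Pi_n$. Since $S_n-S_{n'}=S_n(1-S_{n'})$, \eqref{disp} bounds its contribution by
\EQ{ \label{Duh2}
 Cn^{-1/2}\int_0^{t-t_1}\min(4^n,\tau^{-1})\,\Pi_n(t-\tau)d\tau.}
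For $0<\tau\le t-t_1$, let $j\in[s,n-1]$ be the largest index with $\tau\le\tau_j$. Then $\tau_j\le4\max(\tau,\tau_n)$, and $j\ge n/3$ because $\tau\le2^{-n}$. As $h_j(t)\le\e$, Lemma \ref{lem:first} gives
\[
 \int_{t-\tau}^t\Pi_n\,dt'\le C_Bj^{-1/4}\tau_j\le C_Bn^{-1/4}\max(\tau,\tau_n).
\]
So the range $\tau\le\tau_n$ contributes at most $C_B$ to the integral in \eqref{Duh2}. Each of the $O(n)$ remaining dyadic ranges contributes at most $C_Bn^{-1/4}$. This proves \eqref{Duh}.

By \eqref{jump} and \eqref{Duh}, the free wave
\[
 w(t):=(S_n-S_{n'})e^{i(t-t_1)\De}u(t_1)
\]
has $\|w\|_\I\ge1$ at the chosen time. By \eqref{locconst}, $\|w\|_\I\ge C^{-1}$ on the whole cell $L$. On the other hand, summing \eqref{Str} over $n'<j\le n$ shows that the integral of $\|w\|_\I^4$ over the $4^{-n}$-neighborhood of $J'$ is at most $C_B4^{-n'}$. Hence each $J'$ accounts for at most $C_B4^{n-n'}$ cells, and
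\[
 4^{-n}\,\#\cF_n\le C_B(1+2^n4^{-s})4^{-(1-c)n}.
\]
Since $c\le1/16$, we have $(1+4c)(1-c)\ge1+2c$ and $1-2c\ge4c$. Therefore \eqref{sum} is at most $C_B4^{-(1+2c)s}$, which gives \eqref{next} for large $s$.
\end{proof}

\section{Counting the concentration times} \label{sect:count}
In this section we assume that $|I|\le1$, that $k$ is large, and that $h_k\le\te$ on $I$. Put
\[
 \cF_n:=\cF_n(I,k,\te),\qquad N_n:=\#\cF_n\qquad(n>k),
\]
and define, for $t\in I$,
\EQ{
 \Te(t):=\begin{cases}\int_{|u-S_{n-1}u|>1}|F|dx&(t\in L\in\cF_n),\\ 0&(t\text{ in no selected cell}).\end{cases}}
By \eqref{select}, the estimates \eqref{split} hold for $\fy=u(t)$ with this $\Te(t)$, at every $t\in I$. Since $\te\le\e/2$, Lemma \ref{lem:next} gives
\EQ{ \label{cell}
 \int_{L\cap I}\Te\,dt\le C4^{-(1+c)n}\qquad(L\in\cF_n).}

\subsection{The number of cells}
\begin{lem} \label{lem:count}
We have $N_n\le2^{cn}$ for all $n>k$. Consequently,
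\EQ{ \label{total}
 \int_I\Te\,dt\le C_B4^{-k}2^{-ck}.}
\end{lem}
\begin{proof}
Let $X:=\sup_nN_n2^{-cn}$, which is finite. Fix $n>k$. Let $I^*$ be the set obtained from $I$ by removing the selected cells of order less than $n/(1+c)$. It is a union of at most $1+C_BX2^{cn/(1+c)}$ intervals. By \eqref{split} and \eqref{cell},
\EQ{
 \int_{I^*}\|Q_nF\|_{H^1}dt&\le C_B2^{cn/2}+C4^n\sum_{j\ge n/(1+c)}X2^{cj}4^{-(1+c)j}\\
 &\le C_B\bigl(2^{cn/2}+X2^{cn/(1+c)}\bigr).}
Hence $I^*$ can be divided into at most $C_B(2^{cn/2}+X2^{cn/(1+c)})$ intervals $I'$ such that $\|Q_nF\|_{L^1(I';H^1)}\le1$.

By \eqref{S} with $\de=c^2/(2p)$ and \eqref{locconst}, for any $t_1\in I$,
\[
 \sum_{L\in\cD_n,\,L\cap I\ne\emptyset}\ \sup_{t\in L}\|e^{i(t-t_1)\De}Q_n\fy\|_\I^p\le C_B2^{c^2n/2}\|Q_n\fy\|_{H^1}^p.
\]
The Duhamel formula and Minkowski's inequality then give, on each $I'$,
\EQ{ \label{cellStr}
 \sum_{L\in\cD_n,\,L\cap I'\ne\emptyset}\ \sup_{t\in L\cap I'}\|Q_nu(t)\|_\I^p\le C_B2^{c^2n/2}.}
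Every $L\in\cF_n$ is disjoint from the removed cells. It contains a time $t\in I$ with $h_n(t)>\te\ge h_{n-1}(t)$, and at that time
\[
 \|Q_nu(t)\|_\I\ge\te(\sqrt n-\sqrt{n-1})\ge\frac{\te}{2\sqrt n}.
\]
Summing \eqref{cellStr} over the intervals $I'$, we conclude that
\[
 N_n2^{-cn}\le C_Bn^{p/2}2^{c^2n/2}\bigl(2^{-cn/2}+X2^{-c^2n/(1+c)}\bigr)\le\frac{1+X}2,
\]
since $n$ is large. Hence $X\le1$. Then \eqref{total} follows from \eqref{cell}.
\end{proof}

\subsection{Almost conservation}
\begin{proof}[Proof of Lemma \ref{lem:AC}]
By subdividing, we may assume that $I=[t_1,t_2]$ has length at most $1$. Put $w:=S_ku$, so that $|w|\le\te\sqrt k$. The function $z\mapsto g(\min(|z|^2,\te^2k))$ has Lipschitz constant at most $C2^{ck/2}$. Hence \eqref{def ek} and \eqref{LP} give
\[
 |E(u)-e_k(u)-E(w)|\le C2^{ck/2}\|u-w\|_1\le C_B2^{-k/2}.
\]
Since $E(u)$ is conserved, it suffices to estimate the variation of $E(w)$. We have
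\[
 \p_tw=i(\De w-F(w))+i(F(w)-S_kF),
\]
and the first term does not change $E(w)$. Therefore
\EQ{ \label{dE}
 |\p_tE(w)|\le2\|\De w-F(w)\|_\I\,\|F(w)-S_kF\|_1.}

We first bound the last factor. Let $K$ be the kernel of $S_k$. It is real, has integral $1$, and maps $u$ to $w$. So the Taylor expansion of $F_k$ at $w(x)$, together with \eqref{Fi}, gives
\[
 |S_k(F_k(u))(x)-F_k(w(x))|\le C2^{ck/2}\int|K(x,y)|\,|u(y)-w(x)|^2dy.
\]
Write $u(y)-w(x)=(u-w)(y)+(w(y)-w(x))$. We use \eqref{LP} for the first term. For the second we use the standard inequality $|w(y)-w(x)|\le Cd(x,y)(w^*(x)+w^*(y))$, where $w^*$ is the maximal function of $|\na w|$. By \eqref{kernel}, the integral on the right then has $L^1_x$ norm at most $CB^24^{-k}$. Since $F_k(w)=F(w)$, \eqref{split} yields
\EQ{ \label{comm}
 \|F(w)-S_kF\|_1\le C_B2^{ck/2}4^{-k}+C\Te.}

For the other factor, we have $\|F(w)\|_\I\le C2^{ck/2}$ and
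\[
 \|\De w\|_\I\le C\sum_{j\le k}4^j\|Q_ju\|_\I\le C_B4^k.
\]
By \eqref{split} and \eqref{total}, $\|Q_jF\|_{L^1(I;H^1)}\le C_B2^{ck/2}$ for $j\le k$. So \eqref{Str2} gives the better averaged bound
\[
 \int_I\|\De w\|_\I dt\le C_B4^k2^{-k/4}2^{ck/2}.
\]
In \eqref{dE}, we use the averaged bound against the first term of \eqref{comm}, and the pointwise bound against $\Te$. By \eqref{total},
\[
 \int_I|\p_tE(w)|dt\le C_B\bigl(2^{(c-1/4)k}+2^{-ck}\bigr)\le C_B2^{-ck}.
\]
This proves Lemma \ref{lem:AC}, and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\section{The case of tori and Zoll surfaces} \label{sect:ex}
\begin{proof}[Proof of Theorem \ref{thm:ex}]
By Bernstein, \eqref{S} holds provided that for every $\de>0$,
\EQ{ \label{Lp}
 \|e^{it\De}S_j\fy\|_{L^p([0,1]\times M)}\le C_\de2^{(1-4/p+\de)j}\|\fy\|_2.}
On flat tori, \eqref{Lp} is known with $p=4$. It is due to Bourgain \cite{Bo93} for the square torus. For an arbitrary lattice it follows from the discrete restriction theorem of Bourgain and Demeter \cite[Theorems 2.2 and 2.4]{BD}.

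On a Zoll surface, we recall the argument of \cite{BGT,He}, with $p=6$. Rescale the metric so that the geodesics have length $2\pi$. By \cite{We,CdV}, there is an integer $\al$ such that every eigenvalue of $-\De$ lies within a bounded distance of some $\mu_m:=(m+\al/4)^2$ with $m\ge0$. Let $\pi_m$ be the projections onto the corresponding clusters, and put $H:=\sum\mu_m\pi_m$. Then $\De+H$ is bounded on $L^2$ and commutes with $H$. Expanding $e^{it(\De+H)}$ in a power series, we may replace $e^{it\De}$ with $e^{-itH}$ in \eqref{Lp}.

Let $N=C2^j$. The divisor bound for sums of two squares gives
\[
 \Bigl\|\sum_{m\le N}c_me^{-it\mu_m}\Bigr\|_{L^4(0,1)}\le C_\de N^\de\|c\|_{\ell^2}.
\]
Interpolating with the trivial $L^\I$ bound, the $L^6(0,1)$ norm is at most $C_\de N^{1/6+\de}\|c\|_{\ell^2}$. We apply this at each $x\in M$. Minkowski's inequality and Sogge's bound $\|\pi_m\|_{L^2\to L^6}\le C(1+m)^{1/6}$ \cite{So} then give \eqref{Lp}, with the factor $N^{1/3+\de}$.
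\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rect}]
Odd reflection identifies $H^1_0(\Om)$ and $H^2\cap H^1_0(\Om)$ with the subspaces of odd functions in $H^1(M)$ and $H^2(M)$, where $M$ is a flat torus or the round sphere. Since $F$ is odd, it also identifies the solutions. By uniqueness, the flow of Theorem \ref{thm:main} preserves these subspaces.
\end{proof}

\appendix

\section{The Morawetz weight} \label{app:weight}
Here we check \eqref{aj}. Put $r:=(4^{-j}+\varrho)^{1/2}$, so that $a_j=2^{-j}r$. Since $|\na\varrho|\le Cr$ and $2^{-j}\le r\le C$, we have $|\na^ir|\le Cr^{1-i}$ for $1\le i\le4$. This gives the bounds on $\na a_j$ and $\De^2a_j$. It also gives the other two away from the diagonal, where $\na^2a_j$ and $Z_j^{-1}$ are $O(2^{-j})$.

Near the diagonal, $|\na\varrho|^2=4\varrho$ and $\na^2\varrho=2\,\mathrm{Id}+O(\varrho)$. Hence
\[
 \na^2a_j=\frac{\mathrm{Id}}{Z_j}-\frac{4^j\na\varrho\otimes\na\varrho}{4Z_j^3}+O(\varrho/Z_j).
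\]
The main part has the eigenvalues $Z_j^{-1}$ and $Z_j^{-3}$, and $\varrho/Z_j\le C2^{-j}$.

\section{Growth of the $H^2$ norm} \label{app:H2}
Let $u$ be a regular solution on $[0,T]$ satisfying \eqref{frac}. Put $\rho:=|u|^2$ and $f:=g'$. The function $u_t\in C([0,T];L^2)$ solves the differentiated equation, and $\im(\bar uu_t)=\frac12\De\rho-|\na u|^2-\rho f(\rho)$. Hence
\[
 \p_t\|u_t\|_2^2=\int f'(\rho)\rho_t\bigl[2|\na u|^2+2\rho f(\rho)-\De\rho\bigr]dx.
\]
The term with $\De\rho$ is removed by modifying the energy:
\EQ{ \label{modE}
 &\p_t\Bigl[\|u_t\|_2^2-\frac12\int f'(\rho)|\na\rho|^2dx\Bigr]\\
 &\quad=\int\rho_t\Bigl[2f'(\rho)\bigl(|\na u|^2+\rho f(\rho)\bigr)+\frac12f''(\rho)|\na\rho|^2\Bigr]dx.}
This identity is justified by mollifying $\rho$ in time.

By \eqref{frac}, the functions $\rho$, $f(\rho)$, $f'(\rho)$ and $f''(\rho)$ are bounded by $R^{C_B}$. Let $Y:=1+\max_{[0,T]}\|u\|_{H^2}$. Interpolating between $H^{1+c/8}$ and $H^2$, we get
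\[
 \|\na u\|_4\le C\|u\|_{H^{3/2}}\le R^{C_B}Y^\gamma,\qquad\gamma:=\frac{1/2-c/8}{1-c/8}<\frac12.
\]
Also $\|u_t\|_2$ and $\|\De u\|_2$ differ by at most $R^{C_B}$. Integrating \eqref{modE} therefore gives $Y^2\le R^{C_B}Y^{1+2\gamma}$. Hence $Y\le R^{C_B}$, which is the second bound in \eqref{growth}.

\end{document}
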